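\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{\bf Explicit generic sections \\ of subspace arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In 1977, Lov\'asz determined the dimension spanned by the intersections of a
family of subspaces with a generic hyperplane. We make the generic section
explicit, in every codimension and over every field. This gives
quasi-polynomial hitting sets for the symbolic matrices of Raz and Wigderson.
It also gives deterministic quasi-polynomial constructions of codes that are
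MDS of all orders at once, and of plane configurations on which every graph
has its generic rigidity rank.
\end{abstract}

\section{Introduction}

Many optimal objects in coding theory and rigidity theory are obtained by
cutting a family of linear spaces with a generic subspace. A random subspace
will do, and the problem is to write one down. The generic answer was
determined by Lov\'asz \cite{Lov} for hyperplanes. Raz and Wigderson
\cite{RW} treated all codimensions, recast the question as a case of
polynomial identity testing, and solved that case in polynomial time when the
family is given. We consider the black-box problem, where the section must be
chosen without knowing the family.

This is the version needed in applications, since one section must serve
exponentially many families. For example, the explicit construction of higher
order MDS codes is an open problem emphasized in \cite{BDG}. The codes built
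there have doubly exponential field size. A quasi-polynomial time construction
for order three was recently found in \cite{CGG}.

An \emph{arrangement} in $F^d$ is a finite non-empty family
$\A=(L_e)_{e\in E}$ of linear subspaces. We write $L_P=\sum_{e\in P}L_e$ and
$a_+=\max(a,0)$, and we set
$$ \rho_k(\A)\,=\,\min_\Pi\,\sum_{P\in\Pi}(\dim L_P-k)_+ , $$
where $\Pi$ runs over all set partitions of $E$. Let $X$ be a
$k{\times}d$-matrix over an extension field of $F$. Extending scalars, we form
the \emph{section} $\A^X=(L_e\cap\ker X)_{e\in E}$. We call $X$
\emph{generic for} $\A$ if $\dim(L_e\cap\ker X)=(\dim L_e-k)_+$ for all $e$,
and the members of $\A^X$ span a space of dimension $\rho_k(\A)$. These are
the values attained by a matrix of $kd$ indeterminates. Our main result is that
a polylogarithmic number of indeterminates suffices.

\begin{thm}\label{thm:main}
For $1\le k<d$ there is an explicit $k{\times}d$-matrix $G_k$ whose entries are
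integer polynomials of degree at most $16d^8$ in $u=O(\log^2 d\,\log 2k)$
variables, and which is generic for every arrangement in $F^d$, over every
field~$F$.
\end{thm}

The matrix is displayed in Section 4. Evaluating it on a grid solves the
black-box problem in quasi-polynomial time.

\begin{thm}\label{thm:hitting}
Let $\Omega$ be a set of $32md^9+1$ elements in an extension of $F$. For every
arrangement $\A$ in $F^d$ with at most $m$ members, one of the
$(md)^{O(\log^2 d\,\log 2k)}$ matrices $G_k(\omega)$, $\omega\in\Omega^u$, is
generic for $\A$.
\end{thm}

In the class ${\rm PIT}(R_{k+1})$ of \cite{RW}, each row of the symbolic matrix
is the contraction of a tensor $a_0\wedge\cdots\wedge a_k$ with the $k$ rows of
$X$. If $X$ has rank $k$ on the $(k{+}1)$-space $L=\langle a_0,\ldots,a_k\rangle$,
then this row spans $L\cap\ker X$. Hence every matrix in that class attains its
symbolic rank on the set in Theorem~\ref{thm:hitting}.

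We next describe two applications. Consider a linear code of length $d$, and
let $V_I$ be the span of the columns of its generator matrix indexed by
$I\subseteq[d]$. Following \cite{BGM1}, the code is ${\rm MDS}(\ell)$ if all
intersections $V_{I_1}\cap\cdots\cap V_{I_\ell}$ have the same dimension as they
do for a generic code.

\begin{thm}\label{thm:codes}
Given $1\le k<d$, one can deterministically construct, in time
$2^{O(\log^4 d)}$, a finite field of characteristic two and a code of length $d$
and dimension $d-k$ over that field which is ${\rm MDS}(\ell)$ for every~$\ell$.
\end{thm}

The product of an ${\rm MDS}(\ell)$ code with the parity code of length $\ell$ is
maximally recoverable \cite{BGM1}. We thus obtain maximally recoverable product
codes, in the sense of \cite{GHK}, with one parity check per column and with any
number of rows, columns and row parities. By \cite{BGM2}, the dual of our code
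meets the generalized Singleton bound for all list sizes simultaneously.

\begin{thm}\label{thm:rigid}
One can deterministically construct, in time $2^{O(\log^3 v)}$, a configuration
of $v$ points in $\mathbb{Z}^2$ at which the rigidity matrix of every graph on
$[v]$ has its generic rank. In particular, every Laman graph on $[v]$ is
infinitesimally rigid on these points.
\end{thm}

Our bounds are quasi-polynomial, and we do not reach polynomial time.
Section 2 provides a curve on which every linear space of matrices attains a
sizable fraction of its maximal rank. In Section 3 we show how approximate
symmetries of the relations in an arrangement lead to a partition. These tools
are combined in Section 4: either a step along the curve improves the section,
or its failure to be generic is visible in two smaller problems at once.
Theorems \ref{thm:hitting}, \ref{thm:codes} and \ref{thm:rigid} are derived in
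Section~5.

\section{One Curve for All Matrix Spaces}

Throughout this section, $K$ is a field containing an element $\gamma\neq0$ of
infinite multiplicative order. We fix $n\ge2$, put $N=4n$, and define
\begin{equation}\label{eq:curve}
Q_i(z)=\prod_{c=0}^{N-1}(z-\gamma^{iN+c}),\qquad
y_i(z)=\prod_{j\in[n]\setminus\{i\}}Q_j(z)\qquad\hbox{for } i\in[n].
\end{equation}
The $Q_i$ are pairwise coprime. Set $\kappa=5(\lfloor\log_{6/5}n^2\rfloor+1)$.

\begin{prop}\label{prop:curve}
Let $A_1,\ldots,A_n$ be matrices over $K$ of a common format, with at most $n$
rows and at most $n$ columns. If $\sum_i y_i(z)A_i$ has rank $r$ over $K(z)$,
then every $K$-linear combination of the $A_i$ has rank at most $\kappa r$.
\end{prop}

We need the subspace designs of Guruswami and Kopparty \cite{GK}. Their use as
a substitute for generic choices follows \cite{BCDZ}.

\begin{lem}\label{lem:design}
Let $V\subset K[z]$ be a space of polynomials of degree at most $D$, with
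$1\le h=\dim V\le n$. Let $V_i$ be the subspace of multiples of $Q_i$ in $V$. Then
$\sum_i\dim V_i\le hD/(3n)$.
\end{lem}

\begin{proof}
Choose a basis $f_1,\ldots,f_h$ of monic polynomials with distinct degrees $D_j$.
The determinant of $(f_j(\gamma^cz))_{0\le c<h,\,1\le j\le h}$ has degree at most
$hD$. It is non-zero, because the coefficient of $z^{D_1+\cdots+D_h}$ is the
Vandermonde determinant of the $\gamma^{D_j}$. Passing to a basis of $V$ that
extends a basis of $V_i$, we see that it vanishes to order at least $\dim V_i$ at
$\gamma^{iN+c}$ for $0\le c\le N-h$. There are at least $3n$ such points for
each~$i$.
\end{proof}

\begin{lem}\label{lem:shrink}
In the setting of Proposition \ref{prop:curve}, suppose that
$\tau=\sum_i\rank A_i$ is positive. After possibly transposing all the matrices,
there is a space $Z$ of row vectors such that $\codim Z\le5r$ and
$\sum_i\dim(ZA_i)\le5\tau/6$.
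\end{lem}

\begin{proof}
The matrix $M=\sum_iA_i/Q_i$ has rank $r$, and $r\ge1$ since the $Q_i$ are
coprime. Let $a$ and $b$ be the Pl\"ucker vectors of its column space and its row
space, each scaled to have coprime polynomial entries. A minor of
$\sum_ix_iA_i$ has degree at most $\rank A_i$ in $x_i$. Therefore
$\prod_iQ_i^{\rank A_i}\cdot\wedge^rM$ is a polynomial matrix of degree at most
$N\tau$. It equals $g\,ab^T$ for some $g\in K(z)$, and coprimality forces $g$ to
be a polynomial. Hence $\deg a+\deg b\le N\tau$. After transposing, we may assume
$\deg a\le2n\tau$.

Let $p$ be the number of rows of $M$. Its left kernel is the orthogonal
complement of its column space, so it has the same Pl\"ucker coordinates up to
sign. By Forney's theorem \cite{For}, a subspace of $K(z)^p$ has a polynomial
basis whose degrees add up to the degree of its coprime Pl\"ucker vector. Thus
the left kernel has a basis $w_1,\ldots,w_{p-r}\in K[z]^p$ with
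$\sum_j\deg w_j\le2n\tau$. The equation $w_jM=0$ implies that $Q_i$ divides
$w_jA_i$ for all $i$.

For a subspace $Z\subseteq K^p$ write $\tau(Z)=\sum_i\dim(ZA_i)$. For real
$\alpha\ge0$ let
$$ \varphi(\alpha)\,=\,\min_Z\,\bigl(\alpha\codim Z+\tau(Z)\bigr), $$
and let $Z_\alpha$ be a minimizer of largest dimension. The function $\varphi$ is
continuous and piecewise linear, with $\varphi(0)=0$. Away from its breakpoints,
its slope is $\codim Z_\alpha$.

We claim that $\deg w_j\le3n\alpha$ implies $w_j\in Z_\alpha\otimes K[z]$.
Let $Z$ be the span of $Z_\alpha$ and the coefficient vectors of $w_j$, and
suppose that $h=\dim(Z/Z_\alpha)>0$. Applying linear forms to $w_j$ identifies
$(Z/Z_\alpha)^*$ with an $h$-dimensional space of polynomials of degree at most
$3n\alpha$. The forms that factor through $ZA_i/Z_\alpha A_i$ give multiples of
$Q_i$. Lemma \ref{lem:design} yields $\tau(Z)-\tau(Z_\alpha)\le\alpha h$. So $Z$
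is a minimizer larger than $Z_\alpha$, and this contradiction proves the claim.

It follows that at least $\codim Z_\alpha-r$ of the $w_j$ have degree greater
than $3n\alpha$. We integrate this count from $0$ to $\alpha_0=\tau/(6r)$ and get
$$ \varphi(\alpha_0)-r\alpha_0\,\le\,\frac1{3n}\sum_j\deg w_j\,\le\,\frac{2\tau}3 . $$
Hence $\varphi(\alpha_0)\le5\tau/6$, and $Z=Z_{\alpha_0}$ satisfies both
inequalities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
Restrict all the matrices to the space $Z$ in Lemma \ref{lem:shrink}. The rank on
the curve does not increase, and the rank of any linear combination drops by at
most $5r$. Initially $\tau\le n^2$, so all the matrices are zero after at most
$\kappa/5$ such steps.
\end{proof}

\section{Relations and Partitions}

We now introduce a numerical invariant of a section, and we study its behavior
under partitions. Let $\A=(L_e)_{e\in E}$ have $m$ members. Its space of
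\emph{relations} is
$$ R(\A)\,=\,\Bigl\{\mu\in\bigoplus_{e\in E}L_e\,:\,\sum_e\mu_e=0\Bigr\}. $$
This has dimension $\nu(\A)=\sum_e\dim L_e-\dim L_E$. A partition $\Pi$ of $E$
into $q$ parts defines the arrangements $\A_P=(L_e)_{e\in P}$ for $P\in\Pi$, and
the arrangement $\A/\Pi=(L_P)_{P\in\Pi}$. Summation over the parts maps $R(\A)$
onto $R(\A/\Pi)$, and
\begin{equation}\label{eq:nu}
\nu(\A)\,=\,\nu(\A/\Pi)+\sum_{P\in\Pi}\nu(\A_P).
\end{equation}
For an integer $j\ge0$ we define
$T_j(\A)=\max_\Pi\bigl(j(|\Pi|-1)-\nu(\A/\Pi)\bigr)$. The one-part partition
shows that $T_j(\A)\ge0$. By restricting the maximum to the coarsenings of a fixed
$\Pi$, and then to its refinements, we obtain
\begin{equation}\label{eq:T}
T_j(\A/\Pi)\le T_j(\A),\qquad
j(q-1)-\nu(\A/\Pi)+\sum_{P\in\Pi}T_j(\A_P)\le T_j(\A).
\end{equation}

A $k{\times}d$-matrix $X$ over an extension field $K$ defines the bilinear form
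$$ M_X:\,(K^k)^E\times(R(\A)\otimes K)\rightarrow K,\qquad
(s,\mu)\mapsto\sum_es_e^T\,X\mu_e . $$
This form depends linearly on $X$. Its right kernel is $R(\A^X)$. Its left kernel
$S(\A,X)$ contains the constant families $s$. We call
$\sigma(\A,X)=\dim S(\A,X)-k$ the \emph{defect}. Computing the rank of $M_X$
from both sides gives
\begin{equation}\label{eq:defect}
\nu(\A^X)\,=\,\nu(\A)-k(m-1)+\sigma(\A,X).
\end{equation}
We subtract the same identity for all the $\A_P$ and use (\ref{eq:nu}) to find
\begin{equation}\label{eq:parts}
\nu(\A^X/\Pi)\,=\,\nu(\A/\Pi)-k(q-1)+\sigma(\A,X)-\sum_{P\in\Pi}\sigma(\A_P,X).
\end{equation}

The algebra $K^E$, with identity $\one$, acts on a direct sum indexed by $E$ by
scaling the summands. Its unital subalgebras are the algebras $K^\Pi$ of
functions that are constant on the parts of a partition $\Pi$. The next lemma
produces such a subalgebra from a space of functions that nearly preserves the
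relations. Its two cases adapt Hamidoune's method of atoms \cite{Ham} and Dyson's
transform from additive combinatorics. Linear versions of these methods appear
in \cite{BSZ} and \cite{HLX}.

\begin{lem}\label{lem:partition}
Let $\B=(B_e)_{e\in E}$ be an arrangement over an infinite field $K$, and set
$R=R(\B)$. Suppose that $U_0R'\subseteq R$, where $U_0\subseteq K^E$ is a subspace
containing $\one$, and $R'\subseteq R$ is a subspace of codimension at most $r$.
For every integer $\theta\ge0$ there is a partition $\Pi$ of $E$ such that
$$ \nu(\B/\Pi)+(\theta+1)\,\delta\,\le\,\theta(|\Pi|-1)+2r, $$
where $\delta$ is the codimension of $U_0\cap K^\Pi$ in $U_0$.
\end{lem}

\begin{proof}
The largest $K^\Pi$-submodule contained in $R$ is $\bigoplus_PR(\B_P)$. By
(\ref{eq:nu}), its codimension in $R$ is $\nu(\B/\Pi)$.

First suppose $\theta\ge1$. For a subspace $U\subseteq K^E$ containing $\one$, let
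$$ \psi(U)=\dim\Bigl\{\mu\in\bigoplus_eB_e:U\mu\subseteq R\Bigr\},\qquad
g(U)=\psi(U)+\theta\dim U . $$
The space defining $\psi(U+U')$ is the intersection of those for $U$ and $U'$, and
the space defining $\psi(U\cap U')$ contains their sum. Hence
$$ g(U+U')+g(U\cap U')\,\ge\,g(U)+g(U'). $$
The maximizers of $g$ are therefore closed under intersection. Let $C$ be the
smallest one. If $a\in C$ is invertible in $K^E$, then $a^{-1}C$ contains $\one$,
and it has the same dimension and the same value of $\psi$ as $C$. This forces
$a^{-1}C=C$. Since $K$ is infinite, $C$ is spanned by its invertible elements. So
$C$ is a subalgebra, say $C=K^\Pi$. The inequality $g(C)\ge g(K\one)$ says that
$\nu(\B/\Pi)\le\theta(|\Pi|-1)$. From $g(U_0+C)\le g(C)$ we get
$g(U_0\cap C)\ge g(U_0)$, that is,
$$ \theta\delta\,\le\,\psi(U_0\cap C)-\psi(U_0)\,\le\,\dim R-\dim R'\,\le\,r . $$
Thus $(\theta+1)\delta\le2r$, as required.

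Now suppose $\theta=0$. Consider all pairs of subspaces $(U,V)$ with
$\one\in U\subseteq U_0$, $UV\subseteq R$ and
$\dim U+\dim V\ge\dim U_0+\dim R-r$. One such pair is $(U_0,R')$. Choose a pair
with $\dim U$ minimal. For $\mu\in V$, put $U'=\{a\in U:a\mu\in V\}$ and
$V'=V+U\mu$. Then $\one\in U'$ and $V'/V\simeq U/U'$. By commutativity,
$U'V'\subseteq UV+U(U'\mu)\subseteq UV$. So $(U',V')$ is another such pair, and
minimality gives $U'=U$. As $\mu$ was arbitrary, $UV\subseteq V$. Hence
$V\subseteq R$ is a module over the algebra $K^\Pi$ generated by $U$, and
$$ \nu(\B/\Pi)+\delta\,\le\,(\dim R-\dim V)+(\dim U_0-\dim U)\,\le\,r. \qedhere $$
\end{proof}

\section{Dividing the Defect}

The matrix $G_k$ is built in rounds. As in the work of Fenner, Gurjar and
Thierauf on matchings \cite{FGT}, each round introduces a few new parameters and
makes progress on all instances at once. We take $n=d^2$ in (\ref{eq:curve}), so
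that $\kappa=O(\log d)$. For $h\le d$, let $W_h(z)$ be the $h{\times}d$-matrix
with entries $y_1(z),\ldots,y_{hd}(z)$, listed row by row.

Let $F$ be a field containing $\gamma$. Fix integers $\theta\ge0$ and
$1\le h\le\min(\theta+1,d)$, and set $j=h+\theta$. We say that an
$h{\times}d$-matrix $X$ over an extension $K$ of $F$ has \emph{error}
$\varepsilon$ if
$$ \sigma(\A,X)\,\le\,T_j(\A)+\varepsilon(m-1) $$
for all arrangements $\A$ in $F^d$ with $m\le d$ members. The number $\theta$
counts the rows that will be added later. The zero matrix has error $h$.

\begin{prop}\label{prop:round}
If $X$ has error $\varepsilon$ and $t,z$ are new variables, then
$X'=X+tW_h(z)$ has error $(1-\frac1{3\kappa})\,\varepsilon$.
\end{prop}

\begin{proof}
We use a standard fact, which goes back to Flanders \cite{Fla}: for bilinear
forms $A$ and $B$, the rank of $A+tB$ is at least $\rank A$ plus the rank of the
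restriction of $B$ to the left and right kernels of $A$. To see this, put $A$ in
diagonal form and take the lowest order term of the corresponding minor.

Fix an arrangement $\A$ in $F^d$ with $m\le d$ members. For an
$h{\times}d$-matrix $Y$, let $\beta_Y$ be the restriction of $M_Y$ to
$S(\A,X)\times R(\A^X)$. Both spaces have dimension at most $n$. Let $r$ be the
largest rank of $\beta_Y$ for $Y\in K^{h\times d}$. By Proposition
\ref{prop:curve}, the form $\beta_{W_h(z)}$ has rank at least $r/\kappa$. Since
$M_{X'}=M_X+tM_{W_h(z)}$, the fact above gives
\begin{equation}\label{eq:gain}
\sigma(\A,X')\,\le\,\sigma(\A,X)-r/\kappa .
\end{equation}

It remains to bound $r$ from below. Choose $Y_0$ with $\rank\beta_{Y_0}=r$, and
let $S'\subseteq S(\A,X)$ and $R'\subseteq R(\A^X)$ be the two kernels of
$\beta_{Y_0}$. Both have codimension $r$. Since $K$ is infinite,
$\beta_{Y_0}+t\beta_Y$ has rank at most $r$ for every $Y$. By the same fact, all
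the $\beta_Y$ vanish on $S'\times R'$. Write $s\in S'$ in coordinates as
$(s^1,\ldots,s^h)$ with $s^c\in K^E$. The vanishing means that
$\sum_es^c_e\mu_e=0$ for all $c$ and all $\mu\in R'$. In other words,
$s^cR'\subseteq R(\A^X)$.

We apply Lemma \ref{lem:partition} to $\B=\A^X$, taking for $U_0$ the span of
$\one$ and all the $s^c$. Since $h\le\theta+1$, we obtain a partition $\Pi$ with
$q$ parts such that
\begin{equation}\label{eq:lemma}
\nu(\A^X/\Pi)+h\delta\,\le\,\theta(q-1)+2r .
\end{equation}
We have $S'\subseteq U_0^{\oplus h}$. Hence the elements of $S'$ that are constant
on the parts of $\Pi$ form a subspace of codimension at most $h\delta$. These lie
in $S(\A/\Pi,X)$, because $R(\A)\rightarrow R(\A/\Pi)$ is onto. Together with
(\ref{eq:parts}), this gives two estimates for the same defect:
\begin{align*}
\sigma(\A,X)\,&\le\,\sigma(\A/\Pi,X)+r+h\delta,\\
\sigma(\A,X)\,&=\,\sum_{P\in\Pi}\sigma(\A_P,X)+h(q-1)-\nu(\A/\Pi)+\nu(\A^X/\Pi).
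\end{align*}
We add them and use (\ref{eq:lemma}) to get
$$ 2\sigma(\A,X)\,\le\,\sigma(\A/\Pi,X)+\sum_{P\in\Pi}\sigma(\A_P,X)
+j(q-1)-\nu(\A/\Pi)+3r . $$
Although $\Pi$ depends on $X$, the arrangements $\A/\Pi$ and $\A_P$ are defined
over $F$, so our hypothesis applies to them. Their sizes satisfy
$(q-1)+\sum_P(|P|-1)=m-1$. Setting $\Delta=\sigma(\A,X)-T_j(\A)$, we conclude from
(\ref{eq:T}) that $2\Delta\le\varepsilon(m-1)+3r$. Now (\ref{eq:gain}) implies
$$ \sigma(\A,X')-T_j(\A)\,\le\,\Bigl(1-\frac2{3\kappa}\Bigr)\Delta
+\frac{\varepsilon(m-1)}{3\kappa}. $$
The result follows since $\Delta\le\varepsilon(m-1)$.
\end{proof}

We can now write down our matrix. Let $J=\lceil3\kappa\ln d^2\rceil$, let $G_0$ be
the matrix with no rows, and define recursively
$$ G_k\,=\,\begin{pmatrix}
\,t_1W_h(z_1)+\cdots+t_JW_h(z_J)\,\\[2pt] G_\theta\end{pmatrix},
\qquad h=\lceil k/2\rceil,\quad\theta=\lfloor k/2\rfloor . $$
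Here $t_i$ and $z_i$ are variables that do not occur in $G_\theta$. If $\gamma$ is
also regarded as a variable, then $G_k$ involves
$u=2J(\lfloor\log_2k\rfloor+1)+1$ variables. Its entries have integer coefficients
and degree at most $1+(n^2-1)N^2\le16d^8$.

\begin{prop}\label{prop:exact}
Let $F$ be a field containing $\gamma$, and let $0\le k<d$. Every arrangement $\A$
in $F^d$ with at most $d$ members satisfies $\sigma(\A,G_k)\le T_k(\A)$.
\end{prop}

\begin{proof}
We use induction on $k$, for all fields at once. The case $k=0$ is trivial. Let $X$
be the upper block of $G_k$. By Proposition \ref{prop:round} with $j=k$, it has
error $h(1-\frac1{3\kappa})^J\le h/d^2$. Defects are integers, so
$\sigma(\A_P,X)\le T_k(\A_P)$ for all non-empty $P\subseteq E$. For any partition
$\Pi$ with $q$ parts, (\ref{eq:parts}) and (\ref{eq:T}) give
\begin{align*}
\theta(q-1)-\nu(\A^X/\Pi)
\,&=\,k(q-1)-\nu(\A/\Pi)+\sum_P\sigma(\A_P,X)-\sigma(\A,X)\\
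&\le\,T_k(\A)-\sigma(\A,X).
\end{align*}
Thus $T_\theta(\A^X)\le T_k(\A)-\sigma(\A,X)$. The arrangement $\A^X$ is defined
over the field $F(t_1,z_1,\ldots,t_J,z_J)$, and the variables of $G_\theta$ are
independent over that field. By induction, $\sigma(\A^X,G_\theta)\le T_\theta(\A^X)$.
Finally, (\ref{eq:defect}) shows that
$\sigma(\A,G_k)=\sigma(\A,X)+\sigma(\A^X,G_\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We adjoin the variable $\gamma$ to $F$ and write $H=\ker G_k$. The arrangement
$(L,L)$ has defect $k-\rank(G_k|_L)$, and it has $T_k=(k-\dim L)_+$. Proposition
\ref{prop:exact} therefore gives $\dim(L\cap H)=(\dim L-k)_+$ for every subspace
$L\subseteq F^d$. Applying this to the spaces $L_P$, we see that
$\dim\sum_e(L_e\cap H)\le\rho_k(\A)$ for every arrangement $\A$.

For the reverse inequality we may discard the members of dimension at most $k$.
Indeed, they meet $H$ in zero, and they contribute zero as singleton parts of a
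partition. If no member remains, there is nothing to prove. If $m\le d$ members
remain, then (\ref{eq:defect}) and Proposition \ref{prop:exact} imply
$$ \dim\sum_e(L_e\cap H)\,=\,\dim L_E-k-\sigma(\A,G_k)
\,\ge\,\dim L_E-k-T_k(\A)\,=\,\rho_k(\A). $$
Now let $m>d$. Regard $\A$ as an arrangement in $F^m$. By the case just proved,
some $k{\times}m$-matrix is generic for $\A$ and for all the $\A_P$. The span of that
section has dimension at most $d$, so it is spanned by at most $d$ members. Hence
$\rho_k(\A)=\rho_k(\A_P)$ for some $P$ with $|P|\le d$. The lower bound for
$\A_P$ then gives the lower bound for $\A$.
\end{proof}

Since $G_k$ is a specialization of the $k{\times}d$-matrix of indeterminates, the
defects of the latter are no larger. The same proof shows that it is generic for
every arrangement, so we recover the formula of \cite{Lov,RW} in all
characteristics.

\section{Codes and Frameworks}

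To obtain the applications, we substitute constants for the $u$ variables of
$G_k$. Suppose that $\A$ has $m$ members, and let the columns of $B_e$ be a basis
of $L_e$. The space $R(\A^X)$ is isomorphic to the kernel of the block matrix
\begin{equation}\label{eq:block}
\begin{pmatrix}B_1&\cdots&B_m\\ XB_1&&\\ &\ddots&\\ &&XB_m\end{pmatrix}.
\end{equation}
Whether $X$ is generic for $\A$ thus depends only on the ranks of (\ref{eq:block})
and of the $XB_e$. For $X=G_k$, choose a non-zero minor of largest size in each of
these matrices, and let $f_\A$ be the product of these minors. This is a non-zero
polynomial of degree at most $2md\cdot16d^8=32md^9$. If $f_\A(\omega)\neq0$, then
all the ranks are preserved, so $G_k(\omega)$ is generic for $\A$.

\begin{proof}[Proof of Theorem \ref{thm:hitting}]
The degree of $f_\A$ is less than $|\Omega|$, so $f_\A$ does not vanish on the
whole grid $\Omega^u$.
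\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codes}]
Let $D=32d^{10}+1$, and let $b$ be the least power of $3$ with $2b\ge D^u$. The
polynomial $x^{2b}+x^b+1$ is irreducible over $\mathbb{F}_2$, since $2$ is a
primitive root modulo every power of $3$. Let $\xi$ be a root, and set
$$ X\,=\,G_k(\xi,\xi^D,\ldots,\xi^{D^{u-1}}). $$
This matrix over $K=\mathbb{F}_2(\xi)$ is computed in time polynomial in
$D^u=2^{O(\log^4d)}$. If $\A$ is an arrangement in $\mathbb{F}_2^d$ with at most $d$
members, then $f_\A(x,x^D,\ldots,x^{D^{u-1}})$ is a non-zero polynomial over
$\mathbb{F}_2$ of degree less than $D^u$. Hence $X$ is generic for $\A$. The same
then holds for any number of members, as in the proof of Theorem \ref{thm:main}:
the one-member arrangements $(L_P)$ give the upper bound, and a suitable
subarrangement with at most $d$ members gives the lower bound.

Our code is $C=\ker X$. It has dimension $d-k$. The columns of a generator matrix
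are the coordinate functions on $C$, so the annihilator of $V_I$ is
$C\cap K^{[d]\setminus I}$. Therefore
$$ \dim(V_{I_1}\cap\cdots\cap V_{I_\ell})
\,=\,d-k-\dim\sum_{i=1}^\ell\bigl(C\cap K^{[d]\setminus I_i}\bigr)
\,=\,d-k-\rho_k(\A), $$
where $\A$ consists of the coordinate subspaces $\mathbb{F}_2^{[d]\setminus I_i}$.
A generic code is the kernel of a matrix of indeterminates, and it gives the same
value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
We use the description of the rigidity matrix due to Lov\'asz and Yemini
\cite{LY}. Let $d=2v\ge4$ and $k=1$, and let $e_1,\ldots,e_v,e'_1,\ldots,e'_v$ be
the standard basis of $\mathbb{Q}^d$. A graph on $[v]$ defines the arrangement $\A$
of planes $L_{ij}=\langle e_i-e_j,\,e'_i-e'_j\rangle$, one for each edge. Points
$(p_i,p'_i)$ correspond to the linear form $X$ with $X(e_i)=-p'_i$ and $X(e'_i)=p_i$.
If $X$ is non-zero on $L_{ij}$, then $L_{ij}\cap\ker X$ is spanned by
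$$ (p_i-p_j)(e_i-e_j)+(p'_i-p'_j)(e'_i-e'_j). $$
This is the row of the rigidity matrix indexed by $ij$. So it suffices to find one
integer vector $X$ that is generic for all these arrangements.

They have at most $d^2$ members, so $\deg f_\A<D=32d^{11}+1$. The absolute values
of the coefficients of an entry of $G_1$ sum to at most $J2^{nN}$. Expanding the
minors gives an explicit integer $\Lambda=2^{d^{O(1)}}$, independent of the graph,
that bounds the coefficients of $f_\A$. A non-zero integer polynomial in one
variable with coefficients bounded by $\Lambda$ does not vanish at
$\xi=\Lambda+1$. Hence $X=G_1(\xi,\xi^D,\ldots,\xi^{D^{u-1}})$ is generic for all
our arrangements. Here $u=O(\log^2v)$, so $X$ is computed in time
$2^{O(\log^3v)}$.
\end{proof}

Several questions are left unanswered. Our fields are much larger than those
provided by the probabilistic method, so we do not attain the field size asked for
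in \cite{BDG}. Unlike the codes in \cite{BDG,CGG}, ours are not constructed as
Reed--Solomon codes. The main obstacle to polynomial time is that each round in
Section 4 uses new variables. We expect that this is unnecessary:

\begin{conj}
Theorem \ref{thm:main} holds with a bounded number of variables and with entries of
degree $d^{O(1)}$.
\end{conj}

\begin{remark}
The recently announced lower bounds for the permanent imply deterministic identity
tests for general low-degree integer circuits of size $s$. The running time derived
in \cite{Goe} is $\exp\exp O(\sqrt{\log s}\,\log\log s)$, which exceeds every
quasi-polynomial. Our proofs do not use these lower bounds. A relative of
Proposition \ref{prop:curve} is the rank combiner of \cite[\S8]{CGZ}, whose
guarantee is of the order of the square root of the original rank. The logarithmic
loss in Proposition \ref{prop:curve} is what keeps our number of rounds
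polylogarithmic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BSZ} C.~Bachoc, O.~Serra and G.~Z\'emor: Revisiting Kneser's theorem for
field extensions, {\em Combinatorica} {\bf 38} (2018).

\bibitem{BCDZ} J.~Brakensiek, Y.~Chen, M.~Dhar and Z.~Zhang: From random to explicit
via subspace designs with applications to local properties and matroids,
{\tt arXiv:2510.13777}.

\bibitem{BDG} J.~Brakensiek, M.~Dhar and S.~Gopi: Improved field size bounds for
higher order MDS codes, {\tt arXiv:2212.11262}.

\bibitem{BGM1} J.~Brakensiek, S.~Gopi and V.~Makam: Lower bounds for maximally
recoverable tensor codes and higher order MDS codes, {\em IEEE Trans.\ Inform.\
Theory} {\bf 68} (2022).

\bibitem{BGM2} J.~Brakensiek, S.~Gopi and V.~Makam: Generic Reed--Solomon codes
achieve list-decoding capacity, {\em Proc.\ STOC} 2023.

\bibitem{CGZ} G.~Chandrasekaran, J.~Goodman and D.~Zuckerman: Quadratic extractors,
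{\tt arXiv:2611.07266}.

\bibitem{CGG} A.~Chatterjee, S.~Ghosh, Z.~Guo, R.~Gurjar, R.~Raj and Z.~Zhang:
Deterministic constructions of Reed--Solomon codes beyond the Johnson bound,
{\tt arXiv:2610.31922}.

\bibitem{FGT} S.~Fenner, R.~Gurjar and T.~Thierauf: Bipartite perfect matching is in
quasi-NC, {\em Proc.\ STOC} 2016.

\bibitem{Fla} H.~Flanders: On spaces of linear transformations with bounded rank,
{\em J.\ London Math.\ Soc.} {\bf 37} (1962).

\bibitem{For} G.~D.~Forney: Minimal bases of rational vector spaces, with
applications to multivariable linear systems, {\em SIAM J.\ Control} {\bf 13} (1975).

\bibitem{Goe} D.~Goel: Deterministic exact matching in subexponential time,
{\tt arXiv:2612.04427}.

\bibitem{GHK} P.~Gopalan, G.~Hu, S.~Kopparty, S.~Saraf, C.~Wang and S.~Yekhanin:
Maximally recoverable codes for grid-like topologies, {\em Proc.\ SODA} 2017.

\bibitem{GK} V.~Guruswami and S.~Kopparty: Explicit subspace designs,
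{\em Combinatorica} {\bf 36} (2016).

\bibitem{Ham} Y.~O.~Hamidoune: On the connectivity of Cayley digraphs,
{\em European J.\ Combin.} {\bf 5} (1984).

\bibitem{HLX} X.~Hou, K.~H.~Leung and Q.~Xiang: A generalization of an addition
theorem of Kneser, {\em J.\ Number Theory} {\bf 97} (2002).

\bibitem{Lov} L.~Lov\'asz: Flats in matroids and geometric graphs, in
{\em Combinatorial Surveys}, Academic Press, 1977.

\bibitem{LY} L.~Lov\'asz and Y.~Yemini: On generic rigidity in the plane,
{\em SIAM J.\ Algebraic Discrete Methods} {\bf 3} (1982).

\bibitem{RW} O.~E.~Raz and A.~Wigderson: Subspace arrangements, graph rigidity and
derandomization through submodular optimization, {\tt arXiv:1901.09423}.

\end{thebibliography}
\end{document}
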